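\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\tc}{\,|\,}

\title{Shearer's inequality for ferromagnets at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ferromagnetic Ising model satisfies Shearer's entropy
inequality up to a factor $\chi$, the norm of its zero-field two-point matrix.
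The bound holds on every graph, at every temperature, for all external fields
and for all weighted families of sets. At zero field the factor $\chi$ is exactly
optimal. As corollaries we obtain a generalized H\"older inequality with the best
exponent, the threshold for sparse reconstruction in every zero-field ferromagnet,
including the critical planar model, and explicit block factorization estimates.
The method also applies to the lattice $\varphi^4$ measure, where it gives a
constant of the optimal order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a product space $\Omega=X^N$. For
$A\subset[N]=\{1,\dots,N\}$ and a bounded function $f\ge0$, write
\[
x_A=(x_i)_{i\in A},\qquad f_A=\mu[f\tc x_A],\qquad
\Ent_\mu f=\mu[f\log f]-\mu[f]\log\mu[f].
\]
A \emph{weight} is a collection $c=(c_A)_{A\subset[N]}$ of nonnegative numbers.
Its degrees are $\deg_i(c)=\sum_{A\ni i}c_A$, and $n_-(c)$, $n_+(c)$ denote the
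smallest and the largest degree. We say that $\mu$ satisfies $SH(C)$ if
\begin{equation}\label{SH}
\sum_A c_A\Ent_\mu f_A\le C\,n_+(c)\,\Ent_\mu f
\end{equation}
for all weights $c$ and all $f$. Shearer's inequality is the statement that
product measures satisfy $SH(1)$; see \cite{MT}. In words, a random set that
contains each site with probability at most $\delta$ carries on average at most
a fraction $\delta$ of the relative entropy. When $c$ is supported on
singletons, \eqref{SH} is the approximate subadditivity of entropy, also known as
entropic independence.

There is a second way of relaxing Shearer's inequality. Let $\mu_B$ be the
conditional law given $x_{B^c}$. The chain rule
\begin{equation}\label{chain}
\Ent_\mu f=\Ent_\mu f_{B^c}+\mu[\Ent_{\mu_B}f]
\end{equation}
shows that $SH(1)$ is equivalent to the case $C=1$ of the block factorization
\begin{equation}\label{BF}
n_-(\alpha)\Ent_\mu f\le C\sum_B\alpha_B\,\mu[\Ent_{\mu_B}f],
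\end{equation}
required for all weights $\alpha$. We call this property $BF(C)$. Its singleton
case is the approximate tensorization of entropy. For $C>1$ the two relaxations
say different things. Applied to the complements of the sets in \eqref{SH},
$BF(C)$ yields only the factor $S-(S-n_+(c))/C$, where $S=\sum_Ac_A$. For sparse
sets this is of order $S$, whereas \eqref{SH} asks for order $n_+(c)$.

Caputo, Menz and Tetali \cite{CMT} established approximate tensorization for
weakly dependent variables and raised the problem of approximate Shearer
estimates. They observed that their result gives no subadditivity, and that none
was available even for the Ising model at high temperature. Since then
\eqref{BF} has been proved under strong spatial mixing \cite{CP}, under spectral
independence \cite{CLV,BCC,GuoPan}, and by stochastic localization \cite{CCP}.
Approximate subadditivity is known under spectral independence, assumed either
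together with a lower bound on the marginals or for all external fields
\cite{AJKPV,BCC,CE}; a recent form is \cite[Lemma 2.2]{GuoPan}. For ferromagnets
such criteria can be combined with the correlation inequality of Ding, Song and
Sun \cite{DSS}, as in \cite{CE} and in the proof by Bauerschmidt and Dagallier
\cite{BD} of the log-Sobolev inequality up to the critical point. This gives
subadditivity with a constant of the order of the susceptibility. It does not
give the optimal constant, and it does not address \eqref{SH} for general
families of sets. Sharp inequalities of this kind are known for measures with
much symmetry, such as Gaussian measures and the uniform measures on the sphere
and on permutations \cite{CLL,BC,CS}.

In this paper we determine the best constant in \eqref{SH} for every zero-field
Ising ferromagnet. It equals the susceptibility, and the same constant works in
the presence of arbitrary external fields. No weak dependence assumption is
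made, so the result covers the critical point and the ordered phase. To our
knowledge \eqref{SH} was not previously known at the critical point with any
nontrivial constant for general weights.

\subsection{Shearer estimates and H\"older inequalities}
We first recall how \eqref{SH} is related to other inequalities. The
equivalence below is the duality of \cite{CC}.

\begin{proposition}\label{dual}
For a weight $c$, the following two statements are equivalent:
\begin{align}
&\sum_Ac_A\Ent_\mu f_A\le\Ent_\mu f
 &&\text{for all bounded }f\ge0;\label{ent}\\
&\mu\Big[\prod_Ag_A^{c_A}\Big]\le\prod_A\mu[g_A]^{c_A}
 &&\text{for all bounded }g_A=g_A(x_A)\ge0.\label{holder}
\end{align}
They imply that, for all $g\in L^2(\mu)$,
\begin{equation}\label{var}
\sum_Ac_A\Var_\mu\big(\mu[g\tc x_A]\big)\le\Var_\mu g.
\end{equation}
\end{proposition}

\begin{proof}
By approximation, all functions in \eqref{ent} and \eqref{holder} may be taken
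bounded away from zero. We use the variational inequality
\begin{equation}\label{gibbs}
\mu[f\log g]\le\Ent_\mu f+\log\mu[g],\qquad \mu[f]=1.
\end{equation}
Assume \eqref{ent}, normalize $\mu[g_A]=1$, and set
$Z=\mu[\prod_Ag_A^{c_A}]$ and $f=Z^{-1}\prod_Ag_A^{c_A}$. Then
\[
\log Z=\sum_Ac_A\,\mu[f_A\log g_A]-\Ent_\mu f
\le\sum_Ac_A\Ent_\mu f_A-\Ent_\mu f\le0 .
\]
Conversely, \eqref{ent} follows from \eqref{gibbs} with $g=\prod_Af_A^{c_A}$
and from \eqref{holder}. Expanding \eqref{ent} at $f=1+\varepsilon g$ to second
order gives \eqref{var} for bounded $g$, and bounded functions are dense in
$L^2(\mu)$.
\end{proof}

\section{Main results}

Except in Section \ref{sec:phi4} and its proof, $X=\{-1,1\}$ and $\mu$ is the
\emph{ferromagnet}
\begin{equation}\label{ising}
\mu(x)=\frac1Z\exp\Big(\sum_{i<j}J_{ij}x_ix_j+\sum_ih_ix_i\Big).
\end{equation}
Here $J$ is a symmetric matrix with nonnegative entries and zero diagonal, and
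$h\in\R^N$ is arbitrary. The inverse temperature is absorbed in $J$. Let
$G_{ij}$ be the expectation of $x_ix_j$ \emph{at $h=0$}, and define the
susceptibility as the Euclidean operator norm
\[
\chi=\|G\|.
\]
The entries of $G$ are nonnegative, so $\chi\le\max_i\sum_jG_{ij}$, with
equality for transitive models. We write $\varrho(M)$ for the spectral radius of
a matrix $M$.

\begin{theorem}\label{main}
Let $\kappa\in[0,\infty)^N$ and $K=\diag(\kappa)$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\varrho(KG)\le1$.
\item[(b)] For every field $h$, every weight $c$ with $\deg_i(c)\le\kappa_i$
for all $i$, and every $f\ge0$,
\[
\sum_Ac_A\Ent_\mu f_A\le\Ent_\mu f .
\]
\item[(c)] At $h=0$, every linear function $g$ satisfies
$\sum_i\kappa_i\Var_\mu(\mu[g\tc x_i])\le\Var_\mu g$.
\end{enumerate}
In particular $\mu$ satisfies $SH(\chi)$ for every $h$. At $h=0$ it does not
satisfy $SH(C)$ for any $C<\chi$.
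\end{theorem}

Thus the worst case in \eqref{SH}, over all families of sets, all functions and
all fields, is given by single sites, infinitesimal linear perturbations and
zero field. At $J=0$ we recover Shearer's inequality.

Theorem \ref{main} follows from a criterion that takes the shape of the sets
into account. For $U\subset[N]$, let $G^U$ be the two-point matrix of the
zero-field model on $U$ with couplings $(J_{ij})_{i,j\in U}$, extended by zero
outside $U\times U$. Griffiths' inequalities \cite[Chapter 3]{FV} give
\begin{equation}\label{griffiths}
0\le G^U_{ij}\le G_{ij}.
\end{equation}

\begin{theorem}\label{master}
Let $c$ be a weight and define
\[
T_{ij}=\sum_{A\ni i}c_A\,G^{A^c\cup\{i\}}_{ij}.
\]
If $\varrho(T)\le1$, then \eqref{ent} holds for every field $h$.
\end{theorem}

Both theorems are proved in Section \ref{sec:proof}. We show that a nonlinear
map associated with \eqref{ent} contracts Lipschitz constants. The principle
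that such a contraction implies an entropy inequality is due to Caputo, M\"unch
and Salez \cite{CMS} and to Caputo and Salez \cite{CS}. In those papers the
contraction comes from couplings whose displacement is bounded almost surely.
No such bound is available here, since one spin can influence a macroscopic
cluster. Instead we use Holley's inequality to place an arbitrary Lipschitz
perturbation of $\mu$ between two perturbations by external fields, and we
control these by \cite{DSS}.

\subsection{Decoupling and hypercontractivity}
The first application extends Finner's inequality \cite{Finner} from product
measures to ferromagnets. Gaussian counterparts can be found in \cite{KLS,CDP}.
Norms of functions are taken in $L^p(\mu)$.

\begin{corollary}\label{cor:holder}
Let $g_k\ge0$ be a function of $x_{A_k}$, for $k=1,\dots,m$.
\begin{enumerate}
\item[(i)] If each site belongs to at most $r\ge1$ of the sets $A_k$, then
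\[
\mu\Big[\prod_kg_k\Big]\le\prod_k\|g_k\|_{r\chi}.
\]
For $h=0$ and $r=1$ the exponent cannot be lowered.
\item[(ii)] Suppose that $m=2$ and that $A_1,A_2$ are disjoint. Let $\theta$ be
the operator norm of $(G_{ij})_{i\in A_1,j\in A_2}$. If $p,q>1$ and
$(p-1)(q-1)\ge\theta^2$, then $\mu[g_1g_2]\le\|g_1\|_p\|g_2\|_q$.
\end{enumerate}
\end{corollary}

For example, arbitrary events $E_k$ supported on disjoint sets satisfy
\[
\mu\Big(\bigcap_kE_k\Big)\le\prod_k\mu(E_k)^{1/\chi}.
\]
The supports may have any size and need not be separated. For $N=2$ and $h=0$,
part (ii) is the two-point hypercontractive inequality of Bonami and Beckner.

\subsection{Sparse reconstruction}
Galicza and Pete \cite{GP1,GP2} asked when a sparse set of spins can carry a
positive fraction of the information about a global observable. In \cite{GP2}
they rule this out for the high temperature Ising model on Euclidean boxes.
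They also give quantitative bounds at the critical point, for planar boxes and,
in sharp form, for the Curie--Weiss model. Theorem \ref{main} locates the
threshold for every ferromagnet.

\begin{corollary}\label{cor:sparse}
Let $\bA\subset[N]$ be a random set, independent of the spins, with
$\PP(i\in\bA)\le\delta$ for all $i$. For every function $g$,
\begin{equation}\label{clue}
\E\big[\Var_\mu(\mu[g\tc x_\bA])\big]\le\chi\delta\,\Var_\mu g .
\end{equation}
If $W$ is a finitely valued random variable and $\bA$ is independent of $(x,W)$,
then the mutual informations satisfy $I(W;x_\bA\tc\bA)\le\chi\delta\,I(W;x)$.

Conversely, suppose that $h=0$ and that $\bA$ contains each site independently
with probability $\delta$. Then some nonzero linear function $g$ satisfies
\begin{equation}\label{cluelow}
\E\big[\Var_\mu(\mu[g\tc x_\bA])\big]\ge
\frac{\chi\delta}{1+\chi\delta}\,\Var_\mu g .
\end{equation}
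\end{corollary}

Hence at density $\delta\ll1/\chi$ no observable can be reconstructed, whatever
the law of $\bA$. At density $\delta\gg1/\chi$ independent sampling recovers a
weighted magnetization almost perfectly.

\subsection{Lattice systems}
Consider the nearest neighbor model on $\Z^d$, $d\ge2$, with coupling $\beta$
and zero field. Let $\mu_\beta$ be its infinite volume limit with free boundary
conditions, and set $\chi(\beta)=\sum_j\mu_\beta[x_0x_j]$.

\begin{corollary}\label{cor:lattice}
For a finite set $\Lambda\subset\Z^d$, the best constant in \eqref{SH} for the
marginal of $\mu_\beta$ on $\Lambda$ is
\[
\chi_\Lambda=\big\|(\mu_\beta[x_ix_j])_{i,j\in\Lambda}\big\|.
\]
Corollary \ref{cor:sparse} holds for this marginal, with $\chi_\Lambda$ in place
of $\chi$. Along cubes $\Lambda\uparrow\Z^d$ one has
$\chi_\Lambda\to\chi(\beta)$, which is finite if and only if $\beta<\beta_c$.
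If $d=2$, $\beta=\beta_c$ and $\Lambda$ is a square of side $L$, then
$\chi_\Lambda\asymp L^{7/4}$.
\end{corollary}

In particular, in a critical planar square the threshold for sparse
reconstruction is at density $L^{-7/4}$, that is, at about $L^{1/4}$ spins.

\subsection{Unbounded spins}\label{sec:phi4}
Let $X=\R$, $a>0$, $b\in\R$, and consider the lattice $\varphi^4$ measure
\begin{equation}\label{phi4}
\mu(dx)=\frac1Z\exp\Big(\sum_{i<j}J_{ij}x_ix_j
+\sum_i\big(h_ix_i-ax_i^4-bx_i^2\big)\Big)dx,
\end{equation}
with $J$ and $h$ as in \eqref{ising}. Define $G$ and $\chi=\|G\|$ as before.

\begin{theorem}\label{th:phi4}
The measure \eqref{phi4} satisfies $SH(1+\|J\|\chi)$ for every $h$. At $h=0$ it
does not satisfy $SH(C)$ for any $C<\chi/\max_iG_{ii}$.
\end{theorem}

The ratio of the two bounds is at most $1+\|J\|\max_iG_{ii}$. The optimal
constant is therefore of order $\chi$ when the couplings and the single site
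variances are of order one, in particular at a critical point. The proof is in
Section \ref{sec:pfphi4}.

\subsection{Approximate tensorization and block factorization}
We return to the Ising model. By \eqref{chain}, Theorem \ref{master} also gives
estimates of the form \eqref{BF}. For a weight $\alpha$, set
\[
\partial(\alpha)=\max_i\sum_{B\not\ni i}\alpha_B\sum_{k\in B}J_{ik},\qquad
\chi_*(\alpha)=\max_{B:\,\alpha_B>0}\ \max_{k}\sum_{j}G^B_{kj}.
\]

\begin{corollary}\label{cor:BF}
The following hold for every field $h$ and every $f\ge0$.
\begin{enumerate}
\item[(i)] If $\chi<2$, then $\mu$ satisfies $BF(1/(2-\chi))$. For $N=2$ and
$h=0$ this constant is optimal.
\item[(ii)] With $\Theta=(\tanh J_{ij})$, one has
$(1-\|\Theta\|)\Ent_\mu f\le\sum_k\mu[\Ent_{\mu_{\{k\}}}f]$.
\item[(iii)] For every weight $\alpha$,
\[
\big(n_-(\alpha)-\partial(\alpha)\chi_*(\alpha)\big)\Ent_\mu f
\le\sum_B\alpha_B\,\mu[\Ent_{\mu_B}f].
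\]
\end{enumerate}
\end{corollary}

Part (ii) is a slight refinement, for ferromagnets, of the row sum bound in
\cite{GuoPan}. Part (iii) is Shearer's inequality with a boundary correction.
As an example, take the nearest neighbor model on the torus $(\Z/L\Z)^d$, and
give weight $R^{-d}$ to each translate of a cube of side $R$, where $2\le R<L$.
Then $n_-(\alpha)=1$, $\partial(\alpha)=2d\beta/R$ and
$\chi_*(\alpha)\le\chi(\beta)$. For every $\beta<\beta_c$ and all fields we get
\[
\Big(1-\frac{2d\beta\chi(\beta)}R\Big)\Ent_\mu f
\le R^{-d}\sum_B\mu[\Ent_{\mu_B}f].
\]

\begin{remark}
We do not determine the optimal constant in \eqref{BF} for a general
ferromagnet. It cannot be bounded by a function of $\chi$ alone: for two spins
$\chi<2$, while the constant in (i) diverges as $J_{12}\to\infty$. It is the
form \eqref{SH} of Shearer's inequality that is governed by the susceptibility
at all temperatures.
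\end{remark}

\section{Proof of Theorems \ref{main} and \ref{master}}\label{sec:proof}

For a finite set $X\subset\R$ and a function $w$ on $X^N$, define
\[
\Lip_j(w)=\max\frac{|w(x)-w(x')|}{|x_j-x_j'|},
\]
where the maximum is over the pairs $x,x'$ that differ exactly at the site $j$.
We regard $\Lip(w)=(\Lip_j(w))_j$ as a vector, and inequalities between vectors
or matrices are understood entrywise. Given a weight $c$, set
\begin{equation}\label{map}
\cT w=\sum_Ac_A\log\mu[e^w\tc x_A].
\end{equation}

\subsection{From contraction to entropy}
The next lemma is a version of the principle of \cite{CMS,CS}. We prove it by an
alternating maximization of Arimoto--Blahut type \cite{Arimoto,Blahut}, which
makes a discussion of extremizers unnecessary.

\begin{lemma}\label{iterate}
Let $\mu$ be a strictly positive probability measure on $X^N$, with $X\subset\R$
finite. Suppose that a nonnegative matrix $T$ satisfies $\varrho(T)\le1$ and
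$\Lip(\cT w)\le T\Lip(w)$ for all $w$. Then \eqref{ent} holds.
\end{lemma}

\begin{proof}
Replacing $c$ by $(1-\varepsilon)c$ multiplies $\cT$ by $1-\varepsilon$, so we
may assume that $\varrho(T)<1$. For $w:X^N\to\R$ put $f=e^w/\mu[e^w]$ and
\[
\Phi(w)=\sum_Ac_A\Ent_\mu f_A-\Ent_\mu f .
\]
By homogeneity and continuity, it is enough to prove that $\Phi(w)\le0$ for all
$w$. We first show that
\begin{equation}\label{monotone}
\Phi(w)\le\Phi(\cT w).
\end{equation}
Let $g=\prod_Af_A^{c_A}$ and $Z=\mu[g]$. The function $g$ is proportional to
$e^{\cT w}$, so the density associated with $\cT w$ is $f'=g/Z$. By
\eqref{gibbs},
\[
\Phi(w)=\mu[f\log g]-\Ent_\mu f\le\log Z .
\]
Since $\mu[f_A]=1$, \eqref{gibbs} also gives
$\Ent_\mu f'_A\ge\mu[f'_A\log f_A]=\mu[f'\log f_A]$. Summing over $A$,
\[
\Phi(\cT w)\ge\mu[f'\log g]-\Ent_\mu f'=\log Z .
\]
This proves \eqref{monotone}. Now $\Lip(\cT^nw)\le T^n\Lip(w)\to0$. The
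densities associated with $\cT^nw$ therefore converge to $1$, and
$\Phi(w)\le\Phi(\cT^nw)\to0$.
\end{proof}

\subsection{Response to a Lipschitz perturbation}
Fix a finite set $U$ and nonnegative couplings on $U$. Let $\pi_g$ be the
ferromagnet on $\{-1,1\}^U$ with field $g\in\R^U$, and let
$G^U_{ij}=\pi_0[y_iy_j]$. We use two known results.

\smallskip\noindent
\emph{Holley's inequality} \cite{Holley}. If two strictly positive probability
measures on $\{-1,1\}^U$ satisfy
\begin{equation}\label{holley}
\nu_1(y\wedge z)\,\nu_2(y\vee z)\ge\nu_1(y)\,\nu_2(z)\qquad\text{for all }y,z,
\end{equation}
then $\nu_1[F]\le\nu_2[F]$ for every increasing function $F$.

\smallskip\noindent
\emph{The Ding--Song--Sun inequality} \cite[Theorem 1.1]{DSS}. For all
$g\in\R^U$, $s\in[0,\infty)^U$ and $j\in U$,
\begin{equation}\label{dss}
\pi_{g+s}[y_j]-\pi_{g-s}[y_j]\le\pi_s[y_j]-\pi_{-s}[y_j].
\end{equation}

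For a strictly positive probability measure $\nu$ and a function $u$, write
\[
\nu^u=\frac{e^u\nu}{\nu[e^u]},\qquad
\ell_i(\nu)=\frac12\log\frac{\nu(y_i=1)}{\nu(y_i=-1)} .
\]
The following estimate is the main step. The perturbation $u$ is arbitrary, and
$\pi_g^u$ need not be a ferromagnet or have positive correlations.

\begin{proposition}\label{response}
For every $g\in\R^U$, every $u:\{-1,1\}^U\to\R$ and every $i\in U$,
\begin{equation}\label{resp}
|\ell_i(\pi_g^u)-\ell_i(\pi_g)|\le\sum_{j\in U}G^U_{ij}\Lip_j(u).
\end{equation}
The same bound holds for $|\pi_g^u[y_i]-\pi_g[y_i]|$.
\end{proposition}

\begin{proof}
Let $s=\Lip(u)$. Since the couplings are nonnegative,
\begin{equation}\label{lattice}
\pi_g(y\wedge z)\,\pi_g(y\vee z)\ge\pi_g(y)\,\pi_g(z).
\end{equation}
Let $D=\{j:y_j=1,\ z_j=-1\}$. The configurations $y$ and $y\wedge z$ differ
exactly on $D$, and so do $z$ and $y\vee z$. Hence
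\begin{align*}
u(y)-u(y\wedge z)&\le2\sum_{j\in D}s_j=s\cdot(y\vee z)-s\cdot z,\\
u(z)-u(y\vee z)&\le2\sum_{j\in D}s_j=s\cdot y-s\cdot(y\wedge z).
\end{align*}
Together with \eqref{lattice}, the first line gives \eqref{holley} for
$(\nu_1,\nu_2)=(\pi_g^u,\pi_{g+s})$. The second line gives it for
$(\nu_1,\nu_2)=(\pi_{g-s},\pi_g^u)$. Taking $F=y_i$, and noting that
$\nu[y_i]=\tanh\ell_i(\nu)$, we find
\begin{equation}\label{sandwich}
\ell_i(\pi_{g-s})\le\ell_i(\pi_g^u)\le\ell_i(\pi_{g+s}).
\end{equation}

It remains to estimate the response to a field. Apply \eqref{dss} with the
vector $te_i$, $t>0$, in place of $s$. The right hand side equals
$2G^U_{ij}\tanh t$. Letting $t\to\infty$ we obtain, for every field $g$ and
every $j\in U$,
\[
\frac{\partial}{\partial g_j}\ell_i(\pi_g)
=\frac12\big(\pi_g[y_j\tc y_i=1]-\pi_g[y_j\tc y_i=-1]\big)\le G^U_{ij}.
\]
We integrate this along the segments from $g$ to $g+s$ and from $g-s$ to $g$.
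Since $s\ge0$, both $\ell_i(\pi_{g+s})-\ell_i(\pi_g)$ and
$\ell_i(\pi_g)-\ell_i(\pi_{g-s})$ are at most $\sum_jG^U_{ij}s_j$. With
\eqref{sandwich} this proves \eqref{resp}. The last assertion holds because
$\tanh$ is $1$-Lipschitz.
\end{proof}

\subsection{Proof of Theorem \ref{master}}
Fix $w$ and $A$, and set $\hat w=\log\mu[e^w\tc x_A]$. If $i\notin A$, then
$\Lip_i(\hat w)=0$. Let $i\in A$, fix a configuration $\tau$ on
$A\setminus\{i\}$, and put $U=A^c\cup\{i\}$. The conditional law of $x_U$ given
$\tau$ is the ferromagnet $\pi_g$ on $U$ with the field
\[
g_j=h_j+\sum_{k\in A\setminus\{i\}}J_{jk}\tau_k .
\]
Let $u=w(\tau,\cdot)$, so that $\Lip_j(u)\le\Lip_j(w)$. For $\sigma=\pm1$, Bayes'
formula gives
\[
\mu[e^w\tc\tau,\,x_i=\sigma]
=\pi_g[e^u]\,\frac{\pi_g^u(y_i=\sigma)}{\pi_g(y_i=\sigma)} .
\]
It follows that
\[
\tfrac12\big(\hat w(\tau,1)-\hat w(\tau,-1)\big)=\ell_i(\pi_g^u)-\ell_i(\pi_g).
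\]
The bound in Proposition \ref{response} does not depend on $g$, and therefore
\[
\Lip_i(\hat w)\le\sum_jG^{A^c\cup\{i\}}_{ij}\Lip_j(w),\qquad i\in A.
\]
Multiplying by $c_A$ and summing over $A$ gives $\Lip(\cT w)\le T\Lip(w)$. The
theorem now follows from Lemma \ref{iterate}. \qed

\subsection{Proof of Theorem \ref{main}}
Assume (a), and let $c$ be as in (b). By \eqref{griffiths}, the matrix of
Theorem \ref{master} satisfies $0\le T\le KG$. The spectral radius is monotone
on nonnegative matrices, so $\varrho(T)\le1$ and (b) follows.

Statement (c) follows from (b) by \eqref{var}, applied to the weight
$c_{\{i\}}=\kappa_i$.

Assume (c). At $h=0$ the spin flip symmetry gives $\mu[x_j\tc x_i]=G_{ij}x_i$.
For $g=v\cdot x$ we thus have $\mu[g\tc x_i]=(Gv)_ix_i$, and (c) reads
\[
\langle v,GKGv\rangle\le\langle v,Gv\rangle\qquad\text{for all }v\in\R^N.
\]
The matrix $G$ is positive definite because $\mu$ has full support. Hence
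$\|G^{1/2}KG^{1/2}\|\le1$. This matrix is similar to $KG$, which proves (a).

The last two assertions are the case of a constant vector $\kappa$. \qed

\begin{remark}
The proof of Theorem \ref{master} uses only the lattice condition
\eqref{lattice} and the bound on $\partial\ell_i/\partial g_j$. It applies to
any strictly positive measure on $\{-1,1\}^N$ that satisfies the lattice
condition, provided $G^U_{ij}$ is replaced by the supremum of that derivative
over all external fields and all pinnings outside $U$.
\end{remark}

\section{Proof of corollaries}

\begin{proof}[Proof of Corollary \ref{cor:holder}]
(i) Let $p=r\chi$, let $m_A$ be the number of indices $k$ with $A_k=A$, and set
$c_A=m_A/p$. Then $n_+(c)\le1/\chi$, so \eqref{holder} holds by Theorem
\ref{main} and Proposition \ref{dual}. When $m_A>0$ take
$g_A=\prod_{k:A_k=A}g_k^{p/m_A}$. Then $\prod_Ag_A^{c_A}=\prod_kg_k$, and
H\"older's inequality gives $\mu[g_A]^{c_A}\le\prod_{k:A_k=A}\|g_k\|_p$. This
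proves the bound. If it held at $h=0$ for the singletons with an exponent
$p<\chi$, then Proposition \ref{dual} would give statement (c) of Theorem
\ref{main} with $\kappa_i=1/p$, contradicting (a).

(ii) Take $c_{A_1}=1/p$, $c_{A_2}=1/q$, and all other weights zero. The rows of
$T$ outside $A_1\cup A_2$ vanish, so $\varrho(T)$ is the spectral radius of the
restriction of $T$ to $A_1\cup A_2$. By \eqref{griffiths}, this restriction is
at most $P^{-1}(I+H)$, where
\[
P=\begin{pmatrix}pI&0\\0&qI\end{pmatrix},\qquad
H=\begin{pmatrix}0&M\\M^{\mathsf T}&0\end{pmatrix},\qquad
M=(G_{ij})_{i\in A_1,j\in A_2}.
\]
The assumption $(p-1)(q-1)\ge\|M\|^2$ says that $P-I-H$ is positive
semidefinite. All eigenvalues of $P^{-1}(I+H)$ are then real and at most $1$.
The spectral radius of a nonnegative matrix is one of its eigenvalues, so
$\varrho(T)\le1$. Now apply Theorem \ref{master} and \eqref{holder} to $g_1^p$
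and $g_2^q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sparse}]
We may assume $\delta>0$. The weight $c_A=\PP(\bA=A)/(\chi\delta)$ has
$n_+(c)\le1/\chi$. Thus \eqref{ent} and \eqref{var} hold, and the latter is
\eqref{clue}. Let $f^z$ be the density with respect to $\mu$ of the law of $x$
given $W=z$. For every $A$,
\[
I(W;x_A)=\sum_z\PP(W=z)\Ent_\mu f^z_A .
\]
Averaging \eqref{ent} over $z$ gives the bound on the mutual information.

For the converse, let $v$ be a unit vector with $Gv=\chi v$. Put $g=v\cdot x$
and $Y=\sum_{i\in\bA}v_ix_i$. Under the joint law of $(\bA,x)$,
\[
\E[g^2]=\chi,\qquad \E[gY]=\delta\chi,\qquad \E[Y^2]=\delta+\delta^2(\chi-1).
\]
Since $Y$ is a function of $(\bA,x_\bA)$, the Cauchy--Schwarz inequality yields
\[
\E\big[\mu[g\tc x_\bA]^2\big]\ge\frac{\E[gY]^2}{\E[Y^2]}
=\frac{\chi\delta}{1-\delta+\chi\delta}\,\chi .
\]
As $\mu[g]=0$, this implies \eqref{cluelow}.
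\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
Apply Theorem \ref{main} to the free measure on a cube $\Lambda'\supset\Lambda$,
with $\kappa_i=1/\chi_\Lambda$ on $\Lambda$ and $\kappa_i=0$ elsewhere. The
spectral radius of $KG$ depends only on the restriction of $G$ to
$\Lambda\times\Lambda$, and it is at most $1$ by Griffiths' inequalities. So the
marginal on $\Lambda$ satisfies $SH(\chi_\Lambda)$. This property passes to the
limit $\Lambda'\uparrow\Z^d$, since the limiting marginal is strictly positive.
The proof that (c) implies (a) uses only full support and the spin flip
symmetry. It therefore applies to the limit and shows that $\chi_\Lambda$ is
optimal. The proof of Corollary \ref{cor:sparse} applies without change.

Bounding the norm above by row sums, and below by testing on the constant
vector, we have
\[
\frac1{|\Lambda|}\sum_{i,j\in\Lambda}\mu_\beta[x_ix_j]\le\chi_\Lambda
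\le\max_{i\in\Lambda}\sum_{j\in\Lambda}\mu_\beta[x_ix_j].
\]
By translation invariance both sides converge to $\chi(\beta)$ along cubes. It
is known that $\chi(\beta)<\infty$ exactly when $\beta<\beta_c$
\cite{ABF,Simon}. At the planar critical point one has
$\mu_{\beta_c}[x_ix_j]\asymp(1+|i-j|)^{-1/4}$ \cite{Wu,DHN}, so both sides are
of order $L^{7/4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BF}]
Let $S=\sum_B\alpha_B$ and $d_i=\deg_i(\alpha)$. Define
\[
Q_{ij}=\sum_{B:\ i\notin B,\ j\in B}\alpha_B\,G^{B\cup\{i\}}_{ij}.
\]
We claim that, if $\gamma\in\R$ and a strictly positive vector $v$ satisfy
\begin{equation}\label{test}
(Qv)_i\le(d_i-\gamma)v_i\qquad\text{for all }i,
\end{equation}
then $\gamma\Ent_\mu f\le\sum_B\alpha_B\,\mu[\Ent_{\mu_B}f]$. Condition
\eqref{test} forces $\gamma\le S$, and by continuity we may assume $\gamma<S$.
For the weight $c_{B^c}=\alpha_B/(S-\gamma)$, the matrix of Theorem
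\ref{master} is
\[
T=\frac{\diag(S-d_i)+Q}{S-\gamma}.
\]
Thus \eqref{test} means that $Tv\le v$, which implies $\varrho(T)\le1$. The
claim follows from Theorem \ref{master} and \eqref{chain}.

Recall that a symmetric nonnegative matrix $M$ has a strictly positive vector
$u$ with $Mu\le\|M\|u$: add the Perron vectors of its irreducible blocks.

(i) We may assume $n_-(\alpha)>0$. Choose such a vector $u$ for $G$ and set
$v_i=u_i/d_i$. Since $Q_{ii}=0$ and $Q_{ij}\le d_jG_{ij}$,
\[
(Qv)_i\le(\chi-1)u_i=\big(d_i-(2-\chi)d_i\big)v_i .
\]
So \eqref{test} holds with $\gamma=(2-\chi)n_-(\alpha)$. For $N=2$ and $h=0$,
write $\theta=\tanh J_{12}$, so that $\chi=1+\theta$. The function $g=x_1+x_2$
has variance $2(1+\theta)$, while
$\sum_k\mu[\Var_{\mu_{\{k\}}}g]=2(1-\theta^2)$. Expanding \eqref{BF} at
$f=1+\varepsilon g$ gives $C\ge1/(1-\theta)=1/(2-\chi)$.

(ii) For unit weights on the singletons, $d_i=1$ and $Q=\Theta$. Take for $v$ a
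strictly positive vector with $\Theta v\le\|\Theta\|v$.

(iii) Let $i\notin B$ and $j\in B$. Conditioning on $x_i=1$ shows that
$G^{B\cup\{i\}}_{ij}=\pi_0^u[y_j]$, where $\pi_0$ is the zero-field model on $B$
and $u=\sum_{k\in B}J_{ik}y_k$. Proposition \ref{response} gives
$G^{B\cup\{i\}}_{ij}\le\sum_{k\in B}J_{ik}G^B_{kj}$. Hence
$\sum_jQ_{ij}\le\partial(\alpha)\chi_*(\alpha)$, and \eqref{test} holds with
$v\equiv1$ and $\gamma=n_-(\alpha)-\partial(\alpha)\chi_*(\alpha)$.
\end{proof}

\section{Proof of Theorem \ref{th:phi4}}\label{sec:pfphi4}

We use the approximation theorem of Simon and Griffiths \cite{SG}. It provides
numbers $\lambda_n>0$ and Ising ferromagnets with spins $\sigma_{i,p}$, where
$i\in[N]$ and $p\in[n]$, with the following properties. Set
$x_i=\lambda_n\sum_p\sigma_{i,p}$. The exponent of the Gibbs weight is
$\sum_{i<j}J_{ij}x_ix_j+\sum_ih_ix_i$ plus ferromagnetic pair couplings, not
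depending on $h$, between spins with the same index $i$. The law $\mu^{(n)}$ of
$(x_i)_i$ converges to \eqref{phi4} weakly and with all moments. In particular
the zero-field two-point matrices $G^{(n)}$ of the variables $x_i$ converge to
$G$.

Fix $n$. The measure $\mu^{(n)}$ is strictly positive on $X_n^N$, for a finite
set $X_n\subset\R$. Let $w:X_n^N\to\R$ and $\hat w=\log\mu^{(n)}[e^w\tc x_A]$.
We claim that
\begin{equation}\label{blocklip}
\Lip_i(\hat w)\le\big((I+JG^{(n)})\Lip(w)\big)_i,\qquad i\in A.
\end{equation}
Fix a configuration $\tau$ on $A\setminus\{i\}$ and two values $s<t$ in $X_n$.
For $z\in\R$, let $\nu_z$ be the ferromagnet on $A^c\times[n]$ in which $x_k$ is
subject to the field
\[
h_k+\sum_{l\in A\setminus\{i\}}J_{kl}\tau_l+J_{ki}z .
\]
When $z\in X_n$, this is the conditional law of these spins given $\tau$ and
$x_i=z$. Put $u=w(\tau,s,\cdot)$. Then
\[
\hat w(\tau,t)-\hat w(\tau,s)
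=\log\frac{\nu_t[e^{w(\tau,t,\cdot)}]}{\nu_t[e^u]}
+\int_s^t\sum_{k\notin A}J_{ik}\big(\nu_z^u[x_k]-\nu_z[x_k]\big)\,dz .
\]
The first term is at most $(t-s)\Lip_i(w)$ in absolute value. As a function of
the Ising spins, $u$ satisfies $\Lip_{(j,p)}(u)\le\lambda_n\Lip_j(w)$. Apply
Proposition \ref{response} at the site $(k,p)$, multiply by $\lambda_n$, and sum
over $p$. With \eqref{griffiths} this gives
\[
\big|\nu_z^u[x_k]-\nu_z[x_k]\big|\le\sum_jG^{(n)}_{kj}\Lip_j(w),
\]
and \eqref{blocklip} follows.

Let $c$ be a weight with $n_+(c)<1/(1+\|J\|\chi)$. By \eqref{blocklip}, the map
\eqref{map} for $\mu^{(n)}$ satisfies
\[
\Lip(\cT w)\le n_+(c)\,(I+JG^{(n)})\Lip(w).
\]
For large $n$ the matrix on the right has norm at most $1$. By Lemma
\ref{iterate} and Proposition \ref{dual}, $\mu^{(n)}$ then satisfies
\eqref{holder}. Letting $n\to\infty$, we get \eqref{holder} for $\mu$ and for
bounded continuous $g_A$. It extends to bounded measurable $g_A$ by almost
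everywhere approximation and dominated convergence. Proposition \ref{dual} now
gives \eqref{ent}. Rescaling $c$ proves $SH(1+\|J\|\chi)$.

Finally let $h=0$ and assume $SH(C)$. Take $g=v\cdot x$, where $v$ is a unit
vector with $Gv=\chi v$. By the Cauchy--Schwarz inequality,
\[
\Var_\mu(\mu[g\tc x_i])\ge\frac{\mu[gx_i]^2}{G_{ii}}=\frac{\chi^2v_i^2}{G_{ii}} .
\]
Summing over $i$ and using \eqref{var} gives $\chi^2/\max_iG_{ii}\le C\chi$.
\qed

\end{document}
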